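\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{example}[thm]{Example}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\Qab}{\Q^{\rm ab}}
\DeclareMathOperator{\Ad}{Ad}
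\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}

\title{Rigid connections and integrality of Stokes data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Simpson's integrality conjecture predicts that the traces of a rigid local system are algebraic integers. We study the analogous problem for the Stokes data of a cohomologically rigid $G$-connection on the projective line. The group $G$ is any semisimple group, the singularities may be irregular and ramified, and the formal monodromy is quasi-unipotent. We prove that all invariants of the Stokes data lie in a cyclotomic field. We prove that they are algebraic integers whenever one of the singularities is toral, for example when it has a regular semisimple leading term. Without this hypothesis we prove integrality at all odd very good primes. For a simple group not of type $A$, this leaves at most the primes $2$, $3$ and $5$. The proof compares the cohomology of a space of Stokes data in characteristic $0$ and in characteristic $p$, and does not use the Langlands correspondence.
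\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The subject of this article is the form which Simpson's integrality conjecture takes in the presence of irregular singularities. Let $G$ be a semisimple group, let $\Sigma=\{x_1,\dots,x_m\}$ be a non-empty finite subset of $\Pb^1(\C)$, and let $j\colon \Pb^1\setminus\Sigma\to\Pb^1$ be the inclusion. A \emph{$G$-connection} is an algebraic principal $G$-bundle $E$ on $\Pb^1\setminus\Sigma$ with a connection. Its poles along $\Sigma$ are arbitrary.

\begin{definition}\label{def:rigid}
A $G$-connection $E$ is \emph{rigid} if $H^*_{dR}(\Pb^1,j_{!*}\ad E)=0$.
\end{definition}

\begin{remark}\label{rmk:standing}
For irreducible $E$ this is cohomological rigidity in the sense of \cite{Kat96,FG09}. From now on the formal monodromy of a rigid connection is assumed to be \emph{quasi-unipotent} at every point of $\Sigma$. In other words, the exponents are rational.
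\end{remark}

The Riemann--Hilbert correspondence describes $E$ by its monodromy together with its Stokes filtrations. These data are parametrized by a scheme $\sY$ over $\Z$ with an action of $G$, which we recall in Subsection \ref{sub:stokes}. The ring $\sA=\Gamma(\sY,\sO)^G$ is the natural integral form of the coordinate ring of the wild character variety. We call the complex numbers $a(E)$, for $a\in\sA$, the \emph{Stokes invariants} of $E$. They include the traces of the monodromy in all representations of $G$.

\begin{conjecture}[Integrality]\label{conj}
The Stokes invariants of a rigid $G$-connection are algebraic integers.
\end{conjecture}

For regular singularities this is the conjecture of Simpson \cite{Sim92} for the punctured line. In general it is what one expects if rigid connections come from exponential periods. The following is known.
\begin{enumerate}
\item For regular singularities and $GL_r$, the conjecture follows from Katz's algorithm \cite{Kat96}. Esnault--Groechenig \cite{EG18} proved integrality of cohomologically rigid local systems in any dimension by means of $\ell$-adic companions, and Klevdal--Patrikis \cite{KP22} extended this to all reductive groups. On curves these local systems are motivic by work of F\ae rgeman \cite{Fae24}. Integral points on non-rigid components are treated in \cite{dJE24,Ope26}. All these results concern tame data.
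\item For irregular singularities and $GL_r$, an irreducible rigid connection can be reduced to rank one by the algorithm of Deligne and Arinkin \cite{Ari10}, which rests on \cite{BE04}. No such algorithm is available for a general group.
\item Many irregular rigid $G$-connections have been constructed, starting with the one of Frenkel--Gross \cite{FG09}; see \cite{Che17,KS21,JY23}. The Stokes data of the Kloosterman and Airy connections are studied by Hohl--Jakob \cite{HJ24}, and Frobenius structures on particular families by Xu--Yi \cite{XY26}.
\end{enumerate}

We are not aware of an earlier result on Conjecture \ref{conj} which allows both an arbitrary group and arbitrary irregular singularities. Our first theorem locates the field in which the invariants lie.

\begin{thm}[Cyclotomic invariants]\label{thm:cyc}
The Stokes invariants of a rigid $G$-connection lie in the maximal abelian extension $\Qab$ of $\Q$.
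\end{thm}

We call a singular point \emph{toral} if the identity component of the automorphism group of the formal connection at that point is a torus. This is the case if the point is irregular and the leading term of the connection is regular semisimple, possibly after a ramified covering and a gauge transformation.

\begin{thm}[Integrality]\label{thm:toral}
Let $E$ be a rigid $G$-connection with at least one toral singular point. Then the Stokes invariants of $E$ are cyclotomic integers.
\end{thm}

Nothing is required of the other singular points. The theorem proves Conjecture \ref{conj} for the Frenkel--Gross connection, the $\theta$-connections of \cite{Che17}, the Coxeter and Airy connections of \cite{KS21}, and all rigid isoclinic connections of \cite{JY23}.

We say that a prime $p$ is \emph{very good} if it is good for the root system of $G$ and does not divide the order of the centre of the simply connected cover of $G$.

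\begin{thm}[Denominators]\label{thm:good}
The Stokes invariants of any rigid $G$-connection are integral at all places above an odd very good prime. Thus, for simple $G$, the only primes which can occur in their denominators are $2$ in types $B$, $C$, $D$, the primes $2,3$ in types $G_2$, $F_4$, $E_6$, $E_7$, the primes $2,3,5$ in type $E_8$, and the divisors of $2r$ in type $A_{r-1}$.
\end{thm}

These results fall short of Conjecture \ref{conj} in one respect: when no singular point is toral, we do not prove integrality at the primes just listed.

\medskip

The proof has three steps. We enlarge $\sY$ by adding flags which are fixed by the formal monodromies. In Section \ref{sec:cells} we cut the resulting scheme into pieces defined by monomial equations in tori. This adapts Mellit's decomposition of $GL_r$-character varieties \cite{Mel19}, which in turn builds on Deodhar's \cite{Deo85}. In Section \ref{sec:coh} we use Springer theory to find the finite set of rigid objects inside the cohomology of this scheme. If the cohomology does not change under reduction modulo $p$, then no rigid object can disappear modulo $p$. The cohomology does change when the exponents are resonant modulo $p$. In Section \ref{sec:def} we therefore deform the exponents, and we use the algebraic structure on the de Rham side to show that the Stokes invariants have no poles along the deformation. The theorems on integrality are deduced in Section \ref{sec:int}.

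\medskip
{\bf Conventions.} The group $G$ is split over $\Z$, with maximal torus $T$, Borel subgroup $B=TU$, Weyl group $W$ and root system $\Phi$. The finite group $\widetilde W=N_G(T)(\Z)$ surjects onto $W$, and its kernel $T(\Z)$ is killed by $2$. For $w\in W$ we write $T^w$ for the fixed subgroup, $(1-w)T$ for the subtorus which is the image of $t\mapsto t\,w(t)^{-1}$, and $T_w=T/(1-w)T$. Cohomology has coefficients in $\Q_\ell$, with $\ell$ invertible on the base.

\section{Preliminaries}\label{sec:prelim}

Subsection \ref{sub:stokes} describes Stokes data as chains of parabolic subgroups. Subsection \ref{sub:rigid} translates rigidity into this language. In Subsection \ref{sub:springer} we record the version of Springer theory which is needed for ramified singularities.

\subsection{Recollection on Stokes data}\label{sub:stokes}

We fix a point of $\Sigma$ with local coordinate $x$, and omit the index $i$ for the moment. After a covering $y^e=x$ and a formal gauge transformation, a $G$-connection takes the form
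\begin{equation}\label{eq:HTL}
d+dq+R\,\frac{dy}{y},\qquad q\in y^{-1}\mathfrak t[y^{-1}],\quad R\in\Lie L,
\end{equation}
where $L\supset T$ is the Levi subgroup whose roots are the $\alpha$ with $\alpha(q)=0$ (see \cite{BV83}). The $W$-orbit of $q$ is the \emph{irregular class}.

For $\theta\in\mathbb R$ outside a discrete set, the leading term of every non-zero $\alpha(q)$ has non-zero real part on the ray $\arg y=\theta/e$. The roots for which this real part is negative are the roots of the unipotent radical of a parabolic subgroup $P_\theta$ with Levi factor $L$. We choose $\theta_0<\dots<\theta_r=\theta_0+2\pi$ in general position, with at most one excluded value between two neighbours. We write $P_k=P_{\theta_k}=LN_k$, and $N_k^-$ for the unipotent radical of the opposite parabolic. The \emph{Stokes groups} are
$$S_k=N_{k-1}\cap N_k^-,\qquad k=1,\dots,r.$$
They are normalized by $L$, and $\sum_k\dim S_k$ is the irregularity of the adjoint connection.

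We normalize $q$ so that $B\subset P_0$, and put $B_L=B\cap L=TU_L$. As $q(e^{2\pi i/e}y)$ is $W$-conjugate to $q(y)$, there is $n\in\widetilde W$ which normalizes $L$ and satisfies $nP_0n^{-1}=P_r$. After multiplying by an element of $\widetilde W\cap L$ we may assume that $n$ normalizes $B_L$. Let $w\in W$ be its image, and let $H=nL$. All these subschemes of $G$ are defined over $\Z$.

\begin{definition}
Let $\sY_i$ be the $\Z$-scheme of tuples $(Q_0,\dots,Q_r,g_i)$, where the $Q_k$ are parabolic subgroups, each pair $(Q_{k-1},Q_k)$ is locally conjugate to $(P_{k-1},P_k)$, and $g_i\in G$ satisfies $g_iQ_0g_i^{-1}=Q_r$. Let $\sY\subset\prod_i\sY_i$ be defined by $g_1\cdots g_m=1$. The group $G$ acts by conjugation, and we set $\sA=\Gamma(\sY,\sO)^G$.
\end{definition}

\begin{example}
Let $V$ be a representation of $G$ over $\Z$. The trace on $V$ of a word in the $g_i^{\pm1}$ lies in $\sA$. If $q=A/x$ with $A$ regular, then $Q_{k-1}$ and $Q_k$ are opposite Borel subgroups whenever $P_{k-1}$ and $P_k$ are. Their intersection is a maximal torus and defines projectors onto the weight spaces of $V$. Traces of words in such projectors and in the $g_i^{\pm1}$ again lie in $\sA$. For $SL_2$ one obtains in this way the product of the two Stokes multipliers.
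\end{example}

Let $\sR_i\to\sY_i$ be the $P_0$-torsor of elements $C\in G$ with $Q_0=CP_0C^{-1}$. Since $P_{k-1}/(P_{k-1}\cap P_k)\simeq S_k$, we have
$$\sR_i=G\times S_1\times\dots\times S_r\times H\times N_0.$$
The point $(C,\sigma_1,\dots,\sigma_r,f,v)$ corresponds to
\begin{equation}\label{eq:coord}
Q_k=\Ad(C\sigma_1\cdots\sigma_k)P_k,\qquad g_i=C\sigma_1\cdots\sigma_r\,f\,v\,C^{-1}.
\end{equation}
The element $f\in H$ is the \emph{formal monodromy}. Changing $C$ by an element of $L$ conjugates $f$. Changing $C$ by an element of $N_0$ does not affect $f$, because $N_{k-1}=S_k(N_{k-1}\cap N_k)$.

We now restore the index $i$. Let $\sR\subset\prod_i\sR_i$ be the preimage of $\sY$, and let
$$\mathbf f=(f_1,\dots,f_m)\colon\sR\to\mathbf H=\prod_iH_i.$$
A \emph{class} in $\mathbf H$ is an orbit for the conjugation action of $\prod_iL_i$. The \emph{orbit} of a geometric point of $\sR$ is the preimage of the $G$-orbit of its image in $\sY$, and its \emph{stabilizer} is the stabilizer of that image. An orbit is irreducible, it maps onto a class, and every $a\in\sA$ is constant on it.

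\begin{thm}[Riemann--Hilbert correspondence]\label{thm:RH}
The groupoid of $G$-connections with the given irregular classes is equivalent to $[\sY(\C)/G(\C)]$. Two such connections are formally isomorphic at $x_i$ if and only if their formal monodromies $f_i$ are $L_i$-conjugate. The automorphism group of the formal connection is $Z_{L_i}(f_i)$.
\end{thm}

This is the Tannakian form of the theorem of Deligne and Malgrange \cite{Mal83}. For reductive groups see \cite{BY15,BBMY22,HJ24}.

\begin{remark}\label{rmk:sc}
A point of $\sY(\C)$ lifts to the corresponding scheme for the simply connected cover of $G$: one lifts $g_1,\dots,g_{m-1}$ arbitrarily. Rigidity and quasi-unipotence are preserved, and elements of $\sA$ pull back to invariant functions over $\Z$. We therefore assume from now on that \emph{$G$ is simply connected}.
\end{remark}

We shall also use that Stokes filtrations depend holomorphically on parameters. This is a consequence of the sectorial splitting theorem with parameters (see \cite{Sib68} and \cite[Chapters 3 and 4]{Moc11}).

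\begin{thm}[Sibuya]\label{thm:sibuya}
Let $V$ be a complex representation of $G$ and $\Lambda$ a complex manifold. Consider a family of connections $d+dq+M(y,\lambda)\,dy/y$ on $V$, where $q$ is fixed and $M$ is holomorphic near $\{0\}\times\Lambda$. In a direction which is not a Stokes direction for $V$, the Stokes filtration of the space of flat sections is a filtration by holomorphic subbundles over $\Lambda$.
\end{thm}

\subsection{Rigid points}\label{sub:rigid}

In the rest of this section we work over an algebraically closed field of characteristic $0$.

\begin{definition}
A point of $\sR$ is \emph{rigid} if its stabilizer is finite and
\begin{equation}\label{eq:num}
\sum_{i=1}^m\Big(\dim G+\sum_k\dim S_{i,k}-\dim Z_{L_i}(f_i)\Big)=2\dim G.
\end{equation}
\end{definition}

The group $H^0_{dR}(\Pb^1,j_{!*}\ad E)$ is the Lie algebra of the automorphism group of $E$. By the Euler--Poincar\'e formula (see \cite{FG09}), the Euler characteristic of $j_{!*}\ad E$ is the right hand side of \eqref{eq:num} minus the left hand side. So a rigid connection gives a rigid point of $\sR(\C)$.

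\begin{lemma}\label{lem:smooth}
\begin{itemize}
\item[(a)] The morphism $\mathbf f$ is smooth at every point with finite stabilizer.
\item[(b)] The orbit of a rigid point lying over a class $\sC$ is open in $\mathbf f^{-1}(\sC)$. In particular there are only finitely many rigid orbits over $\sC$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) it suffices to show that the differential of $g_1\cdots g_m\colon\prod_i\sR_i\to G$ is surjective when the $f_i$ are kept fixed. Let $\xi\in\mathfrak g$ be orthogonal to its image for the Killing form. Varying $C_1,\dots,C_m$ in this order shows that $\xi$ is fixed by $g_1,\dots,g_m$.

We now fix $i$ and use \eqref{eq:coord}. Varying $v$ shows that $\xi$ is orthogonal to $\Ad(C)\Lie N_0$. Hence $\xi\in\Lie Q_0$, and therefore $\xi\in\Lie Q_r$. Suppose that $\xi\in\Lie Q_k$, and put $\xi_k=\Ad(C\sigma_1\cdots\sigma_k)^{-1}\xi\in\Lie P_k$. Varying $\sigma_k$ shows that $\xi_k$ is orthogonal to $\Lie S_k$. Thus $\xi_k\in\Lie(P_k\cap P_{k-1})$, and since $\sigma_k\in P_{k-1}$ we obtain $\xi\in\Lie Q_{k-1}$. It follows that $\xi$ lies in the Lie algebra of the stabilizer, so $\xi=0$.

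By (a), the scheme $\mathbf f^{-1}(\sC)$ is smooth along the orbit, of dimension
$$\sum_i\Big(\dim G+\sum_k\dim S_{i,k}+\dim L_i-\dim Z_{L_i}(f_i)+\dim N_{i,0}\Big)-\dim G.$$
By \eqref{eq:num} this equals $\dim G+\sum_i\dim P_{i,0}$, which is the dimension of the orbit. This proves (b).
\end{proof}

\subsection{The Springer map for a coset of a Levi subgroup}\label{sub:springer}

We omit the index $i$ again. For $d\in T$ let $D=d\cdot(1-w)T$. The set $nD$ is a single $T$-conjugacy class, and $nDU_L$ is stable under conjugation by $B_L$. We define
$$\widetilde H_D=\{(f,lB_L)\in H\times L/B_L\ :\ l^{-1}fl\in nDU_L\}.$$
It is smooth and irreducible of dimension $\dim L-\dim T^w$, and the projection $\mu\colon\widetilde H_D\to H$ is proper. The definition makes sense over any ring over which $d$ is given.

\begin{lemma}\label{lem:fibres}
Let $s=nd$ and $M=Z_L(s)^0$. Then $M$ is reductive with maximal torus $(T^w)^0$. The image of $\mu$ is the union of the finitely many classes of the elements $su$ with $u\in M$ unipotent. The fibres over each such class $\sC$ have dimension $\frac12(\dim\widetilde H_D-\dim\sC)$.
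\end{lemma}

\begin{proof}
The element $s$ is semisimple, since a power of it lies in $T$. So $M$ is reductive. In the group $\langle n\rangle T\ltimes U_L$, unipotent elements lie in $U_L$ and semisimple elements are $U_L$-conjugate to elements of $\langle n\rangle T$. Hence the semisimple part of an element of $nDU_L$ is $B_L$-conjugate to $s$.

It follows that $\mu^{-1}(s)=Z_L(s)/Z_{B_L}(s)$. This variety is complete, so $Z_{B_L}(s)^0=(T^w)^0\ltimes Z_{U_L}(s)$ is a Borel subgroup of $M$. Thus $\mu^{-1}(s)$ is a finite union of copies of the flag variety of $M$. For $u\in M$ unipotent, $\mu^{-1}(su)$ is the fixed locus of $u$ in $\mu^{-1}(s)$. By the dimension formula for Springer fibres \cite{Ste76}, it is non-empty of dimension
$$\tfrac12\big(\dim Z_M(u)-\dim T^w\big)=\tfrac12\big(\dim Z_L(su)-\dim T^w\big).\qedhere$$
\end{proof}

For $d_1,\dots,d_m\in T$ we form the product $\boldsymbol\mu\colon\widetilde{\mathbf H}_D=\prod_i\widetilde H_{D_i}\to\mathbf H$.

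\begin{corollary}\label{cor:split}
Let $\sC$ be a union of classes of the same dimension in the image of $\boldsymbol\mu$, and let $b$ be the dimension of the fibres over $\sC$. On the open set $\mathbf H^\circ=\mathbf H\setminus(\overline\sC\setminus\sC)$, restriction to $\sC$ followed by the trace map is a split surjection
$$R\boldsymbol\mu_*\Q_\ell\to\Q_{\ell,\sC}(-b)[-2b].$$
\end{corollary}

\begin{proof}
By Lemma \ref{lem:fibres} the map $\boldsymbol\mu$ is semismall, and every class in its image is a relevant stratum. The decomposition theorem for semismall maps \cite{BBD82,BM83} says that $R\boldsymbol\mu_*\Q_\ell[\dim\widetilde{\mathbf H}_D]$ is the direct sum, over the relevant strata, of the intersection complexes of the local systems formed by the top cohomology of the fibres. As $\sC$ is closed in $\mathbf H^\circ$, the map $R\boldsymbol\mu_*\Q_\ell\to(R^{2b}\boldsymbol\mu_*\Q_\ell)|_\sC[-2b]$ splits there. The local system $R^{2b}\boldsymbol\mu_*\Q_\ell(b)|_\sC$ is the permutation local system on the $b$-dimensional components of the fibres. The trace is the sum of the coordinates, which has a section.
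\end{proof}

\begin{corollary}\label{cor:normal}
A rigid connection is represented by a point $\rho_0\in\sR(\overline\Q)$ whose formal monodromies have Jordan decompositions $f_i=s_iu_i$, with $s_i=n_it_i$ and $t_i\in T$ of finite order.
\end{corollary}

\begin{proof}
Every automorphism of $L$ preserves a Borel subgroup \cite[Theorem 7.2]{Ste68}, so $f$ is $L$-conjugate to an element of $nB_L$. By Lemma \ref{lem:fibres} we may assume that its semisimple part is $nt$ with $t\in T$. If $k\ge1$ satisfies $n^k=(nt)^k=1$, then the image of $t$ in $T_w$ is killed by $k$. After conjugating by $T$, the element $t$ has finite order. The class $\sC$ of $(f_i)$ is then defined over $\overline\Q$. The orbit is open in $\mathbf f^{-1}(\sC)$, and so it contains a $\overline\Q$-point.
\end{proof}

\section{A cell decomposition}\label{sec:cells}

In this section the base is a noetherian ring $R$. We fix $d_1,\dots,d_m\in T(R)$, put $D_i=d_i\cdot(1-w_i)T$, and study the $R$-scheme
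\begin{equation}\label{eq:X}
X=\sR\times_{\mathbf H}\widetilde{\mathbf H}_D .
\end{equation}
Our aim is Proposition \ref{prop:cells}, which reduces its cohomology to that of monomial equations.

For two schemes over a given base we write $V\approx V'$ if $V\times\A^k\simeq V'\times\A^{k'}$ over that base for some $k,k'$. We say that $V$ is \emph{built from} a collection of schemes if it belongs to the smallest collection which contains the given one and the empty scheme, is closed under $\approx$, and contains a scheme as soon as it contains a closed subscheme and its complement. Nilpotents play no role and are ignored in decompositions.

\begin{definition}\label{def:adm}
A \emph{monomial map} is a morphism $\delta\colon T'\to T$, $t\mapsto c\,\varphi(t)$, where $T'$ is a split torus, $\varphi$ is a homomorphism and $c\in T(R)$. It is \emph{admissible} if
\begin{itemize}
\item[(a)] the lattice $\varphi_*X_*(T')\subset X_*(T)$ is generated by coroots;
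\item[(b)] $c=\varepsilon\prod_{i=1}^mv_i(d_i)$ for some $\varepsilon\in T(\Z)$ and $v_1,\dots,v_m\in W$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:cells}
The scheme $X$ is built from the schemes $\delta^{-1}(1)$, where $\delta$ runs over the admissible monomial maps.
\end{proposition}

\subsection{Words}

For schemes $V,V'$ over $G$ we write $V\cdot V'$ for $V\times V'$, mapped to $G$ by the product. Subschemes of $G$, elements of $\widetilde W$ and monomial maps are viewed as schemes over $G$. We will use two substitutions repeatedly. First, a factor $U$ absorbs any adjacent $U$-valued function of the other variables. Second, if $\delta$ is a monomial map and $n\in\widetilde W$ lifts $v\in W$, then
$$\delta\cdot U\simeq U\cdot\delta,\qquad \delta\cdot n\simeq n\cdot v^{-1}(\delta).$$

Let $U_v=U\cap vU^-v^{-1}$. Multiplication gives $U_v\times(U\cap vUv^{-1})\simeq U$. Hence we have, over $G$,
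\begin{equation}\label{eq:a}
U_v\cdot n\cdot U\ \approx\ U\cdot n\cdot U\ \approx\ U\cdot n\cdot U_{v^{-1}},
\end{equation}
where the second relation follows from the first by inversion. If $n'$ lifts $v'$ and the lengths satisfy $l(vv')=l(v)+l(v')$, then $vU_{v'}v^{-1}\subset U$, and so
\begin{equation}\label{eq:b}
U\cdot n\cdot U\cdot n'\cdot U\ \approx\ U\cdot nn'\cdot U.
\end{equation}

A \emph{word} is a scheme over $G$ of the form $U\cdot n_1\cdot U\cdots n_k\cdot U\cdot\delta$, with $n_1,\dots,n_k\in\widetilde W$ and $\delta$ monomial. We call $\delta$ its \emph{torus part}.

\begin{lemma}\label{lem:words}
A word with torus part $\delta$ is built, over $G$, from words $U\cdot n\cdot U\cdot\delta'$, where $\delta'$ is the product of $\delta$, an element of $T(\Z)$ and some coroots $\G_m\to T$.
\end{lemma}

\begin{proof}
For a simple root $\alpha$, let $x_\alpha\colon\G_a\to U$ be the root subgroup, and let $n_\alpha\in\widetilde W$ be the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in SL_2$. By \eqref{eq:b} we may assume that $n_2,\dots,n_k$ are of the form $n_\alpha$. By induction it is then enough to treat $U\cdot n\cdot U\cdot n_\alpha\cdot U$.

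If the lengths add, we apply \eqref{eq:b}. Otherwise $n=n'n_\alpha$, where $n'$ conjugates $x_\alpha(\G_a)$ into $U$. By \eqref{eq:a} we may replace the middle factor $U$ by $x_\alpha(z)$, $z\in\A^1$. On the closed subscheme $z=0$ we obtain $U\cdot n'n_\alpha^2\cdot U$. On its complement we use the identity
$$n_\alpha x_\alpha(z)n_\alpha=x_\alpha(-z^{-1})\,n_\alpha\,\alpha^\vee(-z)\,x_\alpha(-z^{-1}),$$
which is checked in $SL_2$. The two outer terms are absorbed, and we obtain $U\cdot n\cdot U\cdot\alpha^\vee$. Moving $\alpha^\vee$ to the end of the word replaces it by another coroot.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cells}}

Let $\beta_i$ be the following scheme over $G$, where we omit the index $i$ on the right:
$$\beta_i=S_1\cdots S_r\cdot n\cdot D\cdot U_L\cdot N_0=S_1\cdots S_r\cdot n\cdot D\cdot U.$$
For a scheme $V$ over $G$, let ${}^GV$ be $G\times V$, mapped to $G$ by conjugation.

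The scheme $X$ maps to $\prod_iL_i/B_{L_i}$. A product of Schubert cells is an affine space, over which $\prod_i L_i\to\prod_iL_i/B_{L_i}$ has a section $(l_i)$. We replace $C_i$ by $C_il_i$. By \eqref{eq:coord}, the part of $X$ over this cell becomes the product of the cell with the fibre over $1$ of ${}^G\beta_1\cdots{}^G\beta_m$. Conjugating by $C_1^{-1}$ identifies this fibre with the product of $G$ and the fibre over $1$ of
\begin{equation}\label{eq:prod}
\beta_1\cdot{}^G\beta_2\cdots{}^G\beta_m.
\end{equation}
By the Bruhat decomposition, $G$ is built from $T$. An extra factor $T$ can be added to the source of a monomial map without affecting admissibility. So it suffices to treat the fibre of \eqref{eq:prod}.

\begin{claim}
We have $\beta_i\approx\omega_i$ for a word $\omega_i$ with torus part $D_i$. The group $B$ acts on $\omega_i$, compatibly with its conjugation action on $G$.
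\end{claim}

\begin{proof}
The groups $B_LN_k$ are Borel subgroups containing $T$. We write $B_LN_k=\dot w_kB\dot w_k^{-1}$ with $\dot w_k\in\widetilde W$, $\dot w_0=1$ and $\dot w_r=n$. Let $n'_k=\dot w_{k-1}^{-1}\dot w_k$, with image $v_k\in W$. The roots of $S_k$ are those which are positive for $B_LN_{k-1}$ and negative for $B_LN_k$. Thus $S_k=\dot w_{k-1}U_{v_k}\dot w_{k-1}^{-1}$. By \eqref{eq:a},
$$\beta_i\simeq U_{v_1}\cdot n'_1\cdots U_{v_r}\cdot n'_r\cdot U\cdot D\ \approx\ U\cdot n'_1\cdot U\cdots n'_r\cdot U\cdot D=:\omega_i.$$
Conjugation by $U$ is absorbed by the first and the last factor $U$. Conjugation by $t\in T$ rescales the factors $U$ and translates $D$ by $w^{-1}(t)t^{-1}\in(1-w)T$, which preserves $D$.
\end{proof}

Let $\omega$ be any word. We decompose $\omega\cdot{}^G\omega_i$ according to the Bruhat cell of the conjugating element. On the cell of $v\in W$ this element is $a\dot vb$, with $a\in U_v$, $b\in B$ and a fixed lift $\dot v\in\widetilde W$. The action of $B$ on $\omega_i$ removes $b$ from the product, and the last factor $U$ of $\omega$ absorbs the left occurrence of $a$. So this piece is isomorphic over $G$ to
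$$B\times\big(\omega\cdot\dot v\cdot\omega_i\cdot\dot v^{-1}\cdot U_v\big).$$
By \eqref{eq:a} we may replace the final $U_v$ by $U$. Up to $\approx$ the piece is therefore a word. Its torus part is the product of a $W$-translate of the torus part of $\omega$, a $W$-translate of $D_i$, and the trivial homomorphism on $T$.

By induction on $m$ and Lemma \ref{lem:words}, the scheme \eqref{eq:prod} is built over $G$ from words $U\cdot n\cdot U\cdot\delta$. Here $\delta$ is the product of one $W$-translate of each $D_i$, an element of $T(\Z)$, some coroots and a trivial homomorphism. The fibre of such a word over $1$ is empty unless $n\in T(\Z)$, and in that case it is $U\times(n\delta)^{-1}(1)$.

The map $n\delta$ satisfies condition (b) of Definition \ref{def:adm}. For condition (a) we have to see that $X_*((1-w)T)$ is generated by coroots. The element $w$ is a product of reflections which fix the fixed space of $w$ pointwise. Hence $(1-w)X_*(T)_\Q$ is spanned by the coroots it contains. These form a Levi subsystem, so they generate a saturated sublattice of the coroot lattice. The coroot lattice is $X_*(T)$, as $G$ is simply connected. This completes the proof. \qed

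\section{Rigid orbits and cohomology}\label{sec:coh}

In this section we show that the cohomology of $X$ detects the rigid orbits. We deduce Theorem \ref{thm:cyc} and a criterion for integrality.

\subsection{The permutation representation}

Let $K$ be a field of characteristic $0$, let $d_i\in T(K)$, and let $\pi\colon X\to\sR_K$ be the projection of \eqref{eq:X}. Let $\rho\in\sR(\overline K)$ be a rigid point in the image of $\pi$. We denote by $\Omega$ the finite set of $\Gal(\overline K/K)$-conjugates of its orbit, and by $Z\subset\sR_{\overline K}$ their union. The closure of $\pi^{-1}(Z)$ is Galois-stable, so it descends to a closed subscheme $Y\subset X$. Let $N=\dim Y$.

\begin{proposition}\label{prop:perm}
There is a Galois-equivariant surjection
$$H^{2N}_c(X_{\overline K})\to\Q_\ell^{\Omega}(-N)$$
which factors through the restriction map to $H^{2N}_c(Y_{\overline K})$.
\end{proposition}

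\begin{proof}
We work over $\overline K$. The set $\sC=\mathbf f(Z)$ is a finite union of classes of the same dimension. Let $b$ and $\mathbf H^\circ$ be as in Corollary \ref{cor:split}. By Lemma \ref{lem:smooth}(b), each member of $\Omega$ is open in $\mathbf f^{-1}(\sC)$. So they are the connected components of $Z$, and $H^{2\dim Z}_c(Z)=\Q_\ell^\Omega(-\dim Z)$.

The set $Y^\circ=\pi^{-1}(Z)$ is open and dense in $Y$, and $N=\dim Z+b$. We define the map of the proposition to be the composition
\begin{equation}\label{eq:comp}
H^{2N}_c(X)\to H^{2N}_c(Y)\xleftarrow{\ \simeq\ }H^{2N}_c(Y^\circ)\to H^{2\dim Z}_c(Z)(-b),
\end{equation}
where the last arrow is the trace along the fibres. It is Galois-equivariant.

There is an open set $\sR^\circ\subset\mathbf f^{-1}(\mathbf H^\circ)$ with $\sR^\circ\cap\mathbf f^{-1}(\sC)=Z$. Put $X^\circ=\pi^{-1}(\sR^\circ)$, so that $X^\circ\cap Y=Y^\circ$. By proper base change and Corollary \ref{cor:split}, the map $R\pi_*\Q_\ell\to\Q_{\ell,Z}(-b)[-2b]$ is a split surjection on $\sR^\circ$. Hence $H^{2N}_c(X^\circ)\to H_c^{2\dim Z}(Z)(-b)$ is surjective. This map is the composition of $H^{2N}_c(X^\circ)\to H^{2N}_c(X)$ with \eqref{eq:comp}. So \eqref{eq:comp} is surjective.
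\end{proof}

\subsection{Proof of Theorem \ref{thm:cyc}}

Let $\rho_0$ and $t_i$ be as in Corollary \ref{cor:normal}. We take $K=\Qab$ and $d_i=t_i$. By Lemma \ref{lem:fibres}, $\rho_0$ lies in the image of $\pi$.

For an admissible monomial map $\delta$, the constant $c$ has finite order. So $\delta^{-1}(1)$ is a disjoint union of split tori over $\Qab$. The $\ell$-adic cyclotomic character of $\Qab$ is trivial, and thus $\Gal(\overline\Q/\Qab)$ acts trivially on the compactly supported cohomology of split tori and of affine spaces. By Proposition \ref{prop:cells} it acts unipotently on $H^*_c(X_{\overline\Q})$. By Proposition \ref{prop:perm} it acts unipotently on the permutation representation $\Q_\ell^\Omega$, and therefore trivially.

This shows that the orbit of $\rho_0$ is stable under $\Gal(\overline\Q/\Qab)$. A function $a\in\sA$ is defined over $\Z$ and is constant on this orbit. Hence $a(\rho_0)\in\Qab$. \qed

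\subsection{Reduction modulo $p$}\label{sub:spec}

Let $\sO$ be a strictly henselian discrete valuation ring with fraction field $K$ of characteristic $0$ and residue field $\kappa$ of characteristic $p$. The field $\kappa$ may be imperfect. Let $\overline\sO$ be the integral closure of $\sO$ in $\overline K$. Let $I_p\subset\Gal(\overline K/K)$ be the wild inertia group, that is, the unique pro-$p$ Sylow subgroup.

\begin{definition}
A separated $\sO$-scheme $V$ of finite type \emph{satisfies $(*)$} if the specialization map
$$H^k_c(V_{\kappa})\to H^k_c(V_{\overline K})^{I_p}$$
is bijective for all $k$.
\end{definition}

Taking $I_p$-invariants is an exact functor, and $I_p$ acts trivially on $\Q_\ell(1)$. By the five lemma and the K\"unneth formula, a scheme which is built from schemes satisfying $(*)$ also satisfies $(*)$. The property is also preserved by products with $\G_m$.

\begin{proposition}\label{prop:int}
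Let $d_i\in T(\sO)$, and assume that $\delta^{-1}(1)$ satisfies $(*)$ for every admissible monomial map $\delta$. Let $\rho\in\sR(\overline K)$ be a rigid point in the image of $\pi$. Then $a(\rho)\in\overline\sO$ for all $a\in\sA$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:cells}, the $\sO$-scheme $X$ satisfies $(*)$. Let $Y\subset X_K$ be as in Proposition \ref{prop:perm}, and let $\overline Y$ be its closure in $X$. Since $\Q_\ell^\Omega(-N)$ has non-zero $I_p$-invariants, the composition
$$H^{2N}_c(X_\kappa)\xrightarrow{\ \simeq\ }H^{2N}_c(X_{\overline K})^{I_p}\to H^{2N}_c(Y_{\overline K})$$
is non-zero. Specialization commutes with restriction to closed subschemes, so this composition factors through $H^{2N}_c(\overline Y_\kappa)$. Hence $\overline Y_\kappa$ is not empty.

A flat $\sO$-scheme of finite type with non-empty special fibre has an $\overline\sO$-point whose generic fibre lies in any prescribed dense open subset. So $\sR$ has an $\overline\sO$-point whose generic fibre lies in a Galois conjugate of the orbit of $\rho$. Thus a Galois conjugate of $a(\rho)$ lies in $\overline\sO$, and so does $a(\rho)$.
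\end{proof}

\section{Deformation of the exponents}\label{sec:def}

Proposition \ref{prop:int} does not apply directly with $d_i=t_i$. For instance, the equation $1=c$ has no solution over $K$ if $c$ is a primitive $p$-th root of unity, but it holds over $\kappa$. The purpose of this section is to prove Proposition \ref{prop:laurent}, which allows us to replace the $t_i$ by generic elements.

Let $E$ be a rigid connection, and let $\rho_0$ and $f_i=s_iu_i$ be as in Corollary \ref{cor:normal}. Put $M_i=Z_{L_i}(s_i)^0$. We fix a subtorus
$$\TT\subset\prod_iZ(M_i)^0,$$
and denote its projections by $\nu_i\colon\TT\to(T^{w_i})^0$. The conditions $Z_{L_i}(s_i\nu_i(t))^0=M_i$ define an open neighbourhood $\TT^\circ$ of $1\in\TT$. For $t\in\TT^\circ$ the elements $f_i\nu_i(t)$ still satisfy \eqref{eq:num}. We set
$$\mathcal Z=\{(\rho,t)\in\sR_{\overline\Q}\times\TT^\circ\ :\ \rho\text{ has finite stabilizer and }\mathbf f(\rho)=(f_i\nu_i(t))_i\}.$$
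By Lemma \ref{lem:smooth}, this scheme is smooth over $\TT^\circ$, and each geometric fibre is contained in finitely many rigid orbits. Let $\mathcal Z_0$ be the connected component of $(\rho_0,1)$. It is irreducible and dominates $\TT$.

Let $a\in\sA$. It takes finitely many values on each geometric fibre of $\mathcal Z_0\to\TT$. So $a|_{\mathcal Z_0}$ is algebraic over the function field $\overline\Q(\TT)$. We denote its monic minimal polynomial by $F_a$.

\begin{proposition}\label{prop:laurent}
The coefficients of $F_a$ are regular functions on $\TT$.
\end{proposition}

\begin{proof}
We work over $\C$. There is a dense open set $\TT^{\circ\circ}\subset\TT^\circ$ on which the coefficients are regular, and such that for $t\in\TT^{\circ\circ}$ every root of $F_a$ at $t$ is a value of $a$ on the fibre of $\mathcal Z_0$. A rational function on $\G_m^k$ is regular if its restriction to a general coset of each coordinate subgroup is regular. It is therefore enough to consider a coset $\tau\mapsto t_0\chi(\tau)$ which meets $\TT^{\circ\circ}$, where $\chi\colon\G_m\to\TT$ is a cocharacter.

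Let $\Gamma'\subset\G_m\times\A^1$ be the closure of the set of pairs $(\tau,a(\rho))$ with $(\rho,t_0\chi(\tau))\in\mathcal Z$. This set is constructible with finite fibres over $\G_m$, so $\dim\Gamma'\le1$. Let $\Gamma$ be an irreducible component of $\Gamma'$ which dominates $\G_m$. It suffices to prove that, on the smooth projective model $\widetilde\Gamma$ of $\Gamma$, the function $a$ has poles only where $\tau$ is $0$ or $\infty$. Indeed, the roots of the restriction of $F_a$ are then integral over $\C[\tau^{\pm1}]$.

\begin{claim}\label{claim:family}
There are a smooth connected complex variety $\Lambda$, a non-constant regular function $\lambda$ on $\Lambda$, and a holomorphic map $\Lambda(\C)\to\Gamma(\C)$ whose first coordinate is $\exp(-2\pi i\lambda)$.
\end{claim}

Assume the claim. After restricting to a curve in $\Lambda$ on which $\lambda$ is not constant, and normalizing, we obtain a holomorphic map from a smooth algebraic curve to $\widetilde\Gamma$. It has an essential singularity at each pole of $\lambda$. It omits the zeros of $\tau$, the poles of $\tau$ and the poles of $a$. If $a$ had a pole where $\tau\neq0,\infty$, the map would omit at least three points of $\widetilde\Gamma$. The complement of these points is hyperbolic, and this contradicts the big Picard theorem.
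\end{proof}

\begin{proof}[Proof of Claim \ref{claim:family}]
We first write down the formal connections which occur. Let $\widehat\nabla_i$ be the formal completion of $E$ at $x_i$, in a trivialization over $\C((x))$. The Lie algebra of $Z_{L_i}(f_i)$ is the space of flat sections of $\ad\widehat\nabla_i$. Thus $\nu_i$ gives a linear map $\xi_i\colon\Lie\TT\to\mathfrak g((x))$ with flat values. We write $t_0=\exp(-2\pi i\lambda_0)$, and for $\lambda\in\C$ we set
$$\widehat\nabla_i(\lambda)=\widehat\nabla_i+\xi_i(\lambda_0+\lambda\chi)\,\frac{dx}{x}.$$
This connection has the same irregular class as $\widehat\nabla_i$. Its formal monodromy is $f_i\nu_i(t_0\chi(\tau))$ with $\tau=\exp(-2\pi i\lambda)$. As $f_i$ is quasi-unipotent, we may choose $e$ in \eqref{eq:HTL} so that $R$ is nilpotent. The flat sections of the adjoint connection are then constant in this gauge. Hence a single formal gauge transformation over $\C((y))$ brings all the $\widehat\nabla_i(\lambda)$ into the form \eqref{eq:HTL}, with the same $q$, and with $R$ an affine function of $\lambda$.

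Every $G$-bundle on $\Pb^1\setminus\Sigma$ is trivial. Theorem \ref{thm:RH} therefore gives, for all but finitely many $\tau\in\C^\times$, the following data: a $\mathfrak g$-valued $1$-form $A$ on $\Pb^1\setminus\Sigma$ such that $(\tau,a(d+A))\in\Gamma$ and $d+A$ has finite automorphism group; a number $\lambda$ with $\exp(-2\pi i\lambda)=\tau$; and elements $h_i\in G(\C((x)))$ such that
\begin{equation}\label{eq:gauge}
h_i\circ(d+A)\circ h_i^{-1}=\widehat\nabla_i(\lambda),\qquad i=1,\dots,m.
\end{equation}
We make one such choice for each $\tau$, and we fix a faithful representation $V$ of $G$. Since $\C^\times$ is uncountable, there is a common bound for the pole orders of $A$ and of the matrices $h_i^{\pm1}$ which is valid for infinitely many $\tau$. The corresponding pairs $(A,\lambda)$ form an infinite subset $\mathcal S$ of a finite-dimensional vector space. Let $\Lambda_0$ be an irreducible component of positive dimension of the Zariski closure of $\mathcal S$. Every dense open subset of $\Lambda_0$ contains infinitely many points of $\mathcal S$, and these have distinct values of $\tau$. In particular $\lambda$ is not constant on $\Lambda_0$.

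With the bound on pole orders fixed, \eqref{eq:gauge} and the conditions $h_i\in G(\C((x)))$ form a countable system of polynomial equations in $(A,\lambda)$ and the coefficients of the $h_i^{\pm1}$. Let $\Xi_k\subset\Lambda_0$ be the set where the first $k$ equations are solvable. It is constructible and contains $\mathcal S\cap\Lambda_0$, so it contains a dense open set. Over $\C$, a countable system of polynomial equations is solvable if all its finite subsystems are. Hence \eqref{eq:gauge} is solvable at every point of $\bigcap_k\Xi_k$.

Let $k$ be large. We choose a smooth connected variety $\Lambda$, \'etale over a dense open subset of $\Lambda_0$, on which the first $k$ equations have a solution in regular functions. Truncating this solution gives meromorphic gauge transformations of $V$, depending regularly on the point of $\Lambda$, for which \eqref{eq:gauge} holds up to terms of high order. We compose them with a truncation of the fixed gauge transformation over $\C((y))$ found above. The family $d+A$ on $V$ then has, near each $x_i$, the form required in Theorem \ref{thm:sibuya}. We may assume that the $\theta_k$ of Subsection \ref{sub:stokes} are not Stokes directions for $V$. The parabolic subgroups in a point of $\sY$ are the stabilizers in $G$ of the Stokes filtrations of $V$. So they, and the monodromies $g_i$, define locally on $\Lambda$ a holomorphic map to $\sY(\C)$, unique up to the action of $G$. In particular
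$$\psi=\big(\exp(-2\pi i\lambda),\,a(d+A)\big)\colon\Lambda(\C)\to\C^\times\times\C$$
is holomorphic.

Outside a countable union of proper analytic subsets of $\Lambda(\C)$, the system \eqref{eq:gauge} is solvable, the stabilizer is finite, and $t_0\chi(\tau)\in\TT^\circ$. At such points $\psi$ takes values in $\Gamma'$. By continuity it does so everywhere. As $\Lambda(\C)$ is a connected manifold, the image lies in one irreducible component of $\Gamma'$. This component has infinitely many points in common with $\Gamma$, coming from $\mathcal S$. So it is equal to $\Gamma$.
\end{proof}

\section{Integrality}\label{sec:int}

We now prove Theorems \ref{thm:toral} and \ref{thm:good}. We keep the notation of Section \ref{sec:def}, and we fix a prime $p$ and an embedding $\overline\Q\subset\overline\Q_p$. We have to show that $a(\rho_0)\in\overline\Z_p$ for all $a\in\sA$.

\subsection{Reduction to the Gauss point}

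Let $\sO_0$ be the ring of integers of a finite extension of $\Q_p$ over which the $t_i$ are defined. For a split torus $\TT'$, we denote by $\sO$ the strict henselization of $\sO_0[\TT']$ at the generic point of its special fibre. It is a discrete valuation ring as in Subsection \ref{sub:spec}, and its valuation extends the Gauss valuation. Let $z\in\TT'(\sO)$ be the tautological point. The residues of the coordinates of $z$ form a $p$-basis of $\kappa$.

We say that $\tilde z\in\TT(\overline\sO)$ is a \emph{Gauss point} if the residues of its coordinates are algebraically independent over $\overline{\mathbb F}_p$.

\begin{lemma}\label{lem:gauss}
Let $d_i\in T(\sO)$. Assume that
\begin{itemize}
\item[(a)] there is a Gauss point $\tilde z$ such that $d_i$ and $t_i\nu_i(\tilde z)$ have the same image in $T_{w_i}$ for all $i$;
\item[(b)] $\delta^{-1}(1)$ satisfies $(*)$ for every admissible monomial map $\delta$.
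\end{itemize}
Then $a(\rho_0)\in\overline\Z_p$ for all $a\in\sA$.
\end{lemma}

\begin{proof}
The point $\tilde z\in\TT(\overline K)$ lies over the generic point of $\TT_{\overline\Q}$. So every root of $F_a$ at $\tilde z$ is of the form $a(\rho)$ with $(\rho,\tilde z)\in\mathcal Z_0(\overline K)$. The point $\rho$ is rigid. By (a) and Lemma \ref{lem:fibres} it lies in the image of $\pi$. By Proposition \ref{prop:int}, all these roots lie in $\overline\sO$. Thus the coefficients of $F_a$ have Gauss norm at most $1$.

By Proposition \ref{prop:laurent} they are Laurent polynomials, and so they belong to $\overline\Z_p[\TT]$. We evaluate the identity $F_a(a)=0$ at the point $(\rho_0,1)$ of $\mathcal Z_0$. It shows that $a(\rho_0)$ is a root of a monic polynomial over $\overline\Z_p$.
\end{proof}

To check (b) we use the elementary divisor theorem. In suitable coordinates on $T'$ and $T$, the scheme $\delta^{-1}(1)$ is the product of a split torus with the scheme defined by
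\begin{equation}\label{eq:smith}
y_k^{e_k}=c_k\quad(1\le k\le h),\qquad\quad 1=c_k\quad(h<k\le\dim T).
\end{equation}
Here the $c_k$ are the coordinates of $c^{-1}$, and the torsion subgroup of $X_*(T)/\varphi_*X_*(T')$ is $\bigoplus_k\Z/e_k$.

\subsection{Proof of Theorem \ref{thm:toral}}

We number the points so that $x_1$ is toral. Then $Z_{L_1}(f_1)^0$ is a torus. It contains $u_1$, so $u_1=1$ and $M_1$ is a torus. By Lemma \ref{lem:fibres}, $M_1=(T^{w_1})^0$.

We take $\TT=M_1$, with $\nu_i$ trivial for $i>1$. We take $\TT'=T$, and
$$d_1=t_1z,\qquad d_i=t_i\quad(i>1).$$
The map $\TT\to T_{w_1}$ is an isogeny. Any lift $\tilde z\in\TT(\overline\sO)$ of the image of $z$ is a Gauss point. This gives condition (a) of Lemma \ref{lem:gauss}.

For an admissible monomial map, $c$ is the product of a point of finite order and of $v_1(z)$, for some $v_1\in W$. Hence the residues of the $c_k$ form a $p$-basis of $\kappa$. If $h<\dim T$, then both fibres of \eqref{eq:smith} are empty. Assume that $h=\dim T$, and let $p^{b_k}$ be the $p$-part of $e_k$. As $\sO$ is strictly henselian, \eqref{eq:smith} is a disjoint union of schemes
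$$V=\Spec\sO[y_1,\dots,y_h]/(y_k^{p^{b_k}}-c'_k),$$
where $c'_k$ is a root of $c_k$ of order prime to $p$. The residues of the $c_k'$ are still a $p$-basis. So $V_\kappa$ is the spectrum of a purely inseparable field extension of $\kappa$. Consequently $V$ is the spectrum of a discrete valuation ring, and $V_K$ is the spectrum of a field of $p$-power degree over $K$. The group $\Gal(\overline K/K)$ acts transitively on $V(\overline K)$. Since this set has $p$-power cardinality, so does $I_p$. Thus $V$ satisfies $(*)$.

Lemma \ref{lem:gauss} now applies for every $p$ and every embedding $\overline\Q\subset\overline\Q_p$. Together with Theorem \ref{thm:cyc}, this proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:good}}

Let $p$ be odd and very good. Recall that $p$ is good for $\Phi$ if and only if $\Z\Phi/\Z\Psi$ has no $p$-torsion for every subset $\Psi\subset\Phi$, and that $\Phi$ and $\Phi^\vee$ have the same good primes \cite[I, \S4]{SS70}. As $p$ is very good, $X^*(T)/\Z\Psi$ has no $p$-torsion either.

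We write $t_i=t_i'\,t_i''$, where $t'_i$ has order prime to $p$ and $t''_i$ has $p$-power order.

\begin{lemma}\label{lem:ppart}
The image of $t_i''$ in $T_{w_i}$ lies in the image of $Z(M_i)^0$.
\end{lemma}

\begin{proof}
We omit the index $i$. For a $w$-orbit $o$ of roots of $L$, the sum $\alpha_o=\sum_{\alpha\in o}\alpha$ lies in $X^*(T)^w=X^*(T_w)$. The operator $\Ad(s)$ permutes the root spaces of $o$ cyclically, and $\Ad(s)^{|o|}$ acts on them by a scalar $\pm\alpha_o(t)$. Let $J$ be the set of orbits for which this scalar is $1$. The roots of $M$ are the restrictions to $(T^w)^0$ of the roots in these orbits. Hence the image of $Z(M)^0$ is the identity component of
$$\Delta=\bigcap_{o\in J}\ker\alpha_o\subset T_w.$$
Since $p$ is odd, the image of $t''$ lies in $\Delta$. It remains to show that $X^*(\Delta)=X^*(T)^w/\langle\alpha_o:o\in J\rangle$ has no $p$-torsion.

Let $\Psi$ be the set of roots of $L$ in the $\Z$-span of $\bigcup_{o\in J}o$. The group $X^*(T)^w/(\Z\Psi)^w$ embeds in $X^*(T)/\Z\Psi$, so it has no $p$-torsion. As $w$ preserves the positive roots of $L$, it permutes a base of $\Psi$. So $(\Z\Psi)^w$ is generated by the $\alpha_{o'}$ with $o'\subset\Psi$. We have to show that each of these lies in the $\Z_{(p)}$-span of the $\alpha_o$ with $o\in J$.

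Let $\beta\in o'$. Let $k$ be the smallest positive integer such that $w^k$ preserves the irreducible component of the root system of $L$ which contains $\beta$. On this component $w^k$ is a diagram automorphism, of order $\epsilon\in\{1,2,3\}$. If $\epsilon=3$, the component has type $D_4$. It then lies in a factor of $G$ of type $E$, because a Weyl group of type $D$ acts by signed permutations and cannot induce triality. In all cases $p\nmid\epsilon$.

The root $\beta$ is an integral combination of roots $\alpha$ of the same component whose orbits $o$ belong to $J$. The operator $1+w+\dots+w^{k\epsilon-1}$ sends such a root to $\alpha_o$ or $\epsilon\alpha_o$, and it sends $\beta$ to $\alpha_{o'}$ or $\epsilon\alpha_{o'}$. This proves the assertion.
\end{proof}

We take $\TT=\TT'=\prod_iZ(M_i)^0$ and $d_i=t_i'\nu_i(z)$. By Lemma \ref{lem:ppart} there is a point $\zeta\in\TT$ of finite order such that $\nu_i(\zeta)$ and $t_i''$ have the same image in $T_{w_i}$ for all $i$. Then $\tilde z=z\zeta^{-1}$ is a Gauss point which satisfies condition (a) of Lemma \ref{lem:gauss}.

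Let $\delta$ be an admissible monomial map. The lattice $\varphi_*X_*(T')$ is generated by coroots, $X_*(T)$ is the coroot lattice, and $p$ is good. So the integers $e_k$ in \eqref{eq:smith} are prime to $p$. As $p$ is odd, each $c_k$ is the product of a root of unity of order prime to $p$ and a character of $\TT'$ evaluated at $z$. Hence $c_k=1$ as soon as its residue is $1$. It follows that \eqref{eq:smith} is a finite disjoint union, possibly empty, of copies of $\Spec\sO$. It satisfies $(*)$, and Lemma \ref{lem:gauss} gives $a(\rho_0)\in\overline\Z_p$. \qed

\section{Concluding observations}\label{sec:rmks}

\subsection{Regular singularities}
If all singularities are regular, then $L_i=G$, and $\sY$ is the scheme of homomorphisms from $\pi_1(\Pb^1\setminus\Sigma)$ to $G$. Theorem \ref{thm:cyc} then has the following consequence, which for $GL_r$ is a corollary of Katz's algorithm.

\begin{corollary}
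Let $G$ be semisimple. An irreducible cohomologically rigid $G$-local system on $\Pb^1\setminus\Sigma$ with quasi-unipotent local monodromy has traces in a cyclotomic field, in every representation of $G$.
\end{corollary}

If one local monodromy is regular semisimple, Theorem \ref{thm:toral} also recovers the integrality of these traces \cite{KP22}, without the use of companions.

\subsection{The remaining primes}
Suppose that no singular point is toral and that $p$ is not very good. Condition $(*)$ can then fail in two ways. The integers $e_k$ in \eqref{eq:smith} may be divisible by $p$, and the $p$-part of $t_i$ need not lie in a torus of deformations. By \cite{KP22}, neither phenomenon produces denominators when the singularities are regular. We do not know whether the same holds in the irregular case.

\begin{question}
Let $E$ be a rigid $G$-connection without toral singular points. Are its Stokes invariants integral at $2$ and at the primes which are not very good?
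\end{question}

\end{document}
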